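\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[in]{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{itheorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\pr}{pr}
\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfY}{\mathsf{Y}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frr}{\mathfrak{r}}

\begin{document}

\title[Just infinite algebras at the Golod--Shafarevich threshold]{Just infinite algebras at the Golod--Shafarevich threshold,\\ Koszul duality, and Frobenius correspondences}
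\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each prime power $q$, we exhibit a Koszul domain with $2q$ generators and $q^2$ quadratic relations which has exponential growth, while all its proper quotients have at most linear growth. Over a finite field, and for $q\ge3$, adding random terms of higher order to these relations gives finitely presented complete local algebras of exponential growth that are just infinite. The Golod--Shafarevich theorem rules out both phenomena if there is one relation fewer. We also give applications to generic quadratic algebras and to Koszul operads.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Much can be learnt about an algebra with $n$ generators and $r$ quadratic relations from the polynomial
\[
1-nt+rt^2 .
\]
If $r\le n^2/4$, the algebra is infinite-dimensional, by the theorem of Golod and Shafarevich \cite{GS,Vi}. A sufficiently general algebra of this kind is Koszul, and its Poincar\'e series is the inverse of that polynomial \cite{PP}. If $r<n^2/4$, the polynomial takes negative values, and this leaves room for more relations: any element of large enough degree can be factored out without destroying exponential growth. This is the mechanism behind Golod's nil algebras \cite{Go} and many later constructions of quotients with prescribed properties; see \cite{BS,Er,EJ}.

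\smallskip

Dotsenko \cite{Do} used two functors from algebras to operads to show how little the Poincar\'e series reveal about the Koszul property. In this paper, we examine what they reveal about ideals in the borderline case $r=n^2/4$, where the polynomial has a double root. The algebra still grows exponentially, but the numerical argument leaves no room for another relation. The obvious example, the tensor product of two free algebras, nevertheless has plenty of large quotients, so one might suspect that only the argument breaks down. We show that the ideals themselves can disappear.

Let $q$ be a power of a prime $p$, and let $B$ be the algebra with generators $e_0,\ldots,e_{2q-1}$ and relations
\begin{equation}\label{eq:rel}
g_{ij}:=e_ie_j-(e_i-e_{i+1}+e_{i+q})\,e_{j+q}=0\qquad(0\le i,j<q).
\end{equation}
Recall that a complete algebra is \emph{just infinite} if it is infinite-dimensional and each of its nonzero closed two-sided ideals has finite codimension. Our main result is the following.

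\begin{itheorem}[{Theorems \ref{th:Structure}, \ref{th:Ideals}, \ref{th:JustInfinite} and Corollary \ref{cor:Generic}}]\leavevmode
\begin{itemize}
\item[(i)] Over any field of characteristic $p$ or $0$, the algebra $B$ is a Koszul domain of global dimension two, and $\dim B_j=(j+1)q^j$. For every nonzero homogeneous ideal $J$, the dimensions of the components of $B/J$ are bounded.
\item[(ii)] Let $\kk$ be a finite field of characteristic $p$, and let $q\ge3$. For almost all power series $h_{ij}$ of order at least three, the complete algebra
\[
\kk\langle\!\langle e_0,\ldots,e_{2q-1}\rangle\!\rangle\big/\,\overline{(g_{ij}+h_{ij})}
\]
is just infinite. Its associated graded algebra is $B$.
\end{itemize}
\end{itheorem}

To the best of our knowledge, no finitely presented just infinite complete local algebra of exponential growth was known before, nor was any finitely presented graded algebra of exponential growth whose proper quotients all grow at most linearly. The graded just infinite algebras of Reichstein, Rogalski and Zhang \cite{RRZ} grow polynomially. The just infinite groups obtained by Ershov and Jaikin-Zapirain \cite{EJ} with Golod--Shafarevich methods are built by imposing infinitely many relations. The finite-dimensional quadratic algebras with few relations due to Wisliceny \cite{Wi} and to Iyudu and Shkarin \cite{IS} depend on a careful choice of all relations, whereas in~(ii) \emph{every} additional relation, of whatever order, makes the algebra finite-dimensional.

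The statement was suggested by an analogy with groups. A product of two free groups has many normal subgroups. An irreducible lattice in a product of two trees can have the same Euler characteristic and yet be just infinite, by the normal subgroup theorems of Margulis \cite{Ma} and of Burger and Mozes \cite{BM}. The algebra $B$ plays the role of such a lattice, although the proofs have nothing in common.

\smallskip

To study $B$, we realise it as a ring of sections attached to the correspondence
\[
z'^{\,q}=\frac1{1-z+z^q}
\]
on the projective line. Rings of this type go back to the twisted homogeneous coordinate rings of Artin and Van den Bergh \cite{AV} and the sheaf bimodules of Van den Bergh \cite{VdB}. In characteristic $p$, one projection of our correspondence is purely inseparable and the other is separable, and this has two consequences. First, all iterates of the correspondence are integral curves, which forces a proper quotient of $B$ to be supported on finitely many points. Second, each point has only one successor, which prevents such a quotient from growing. Part~(ii) is then obtained by showing that the remaining small quotients lead to a countable list of rings, and excluding each of them by counting surjections, in the spirit of \cite{BBH}.

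\smallskip

We also show that (i) holds for generic quadratic algebras with $2q$ generators and $q^2$ relations (Corollary~\ref{cor:Generic}), and we transfer it to operads (Corollary~\ref{cor:Operad}). Let us say what we do not prove. The graded algebra $B$ is not itself just infinite, since sending every $e_i$ to $t$ maps it onto $\kk[t]$. We do not know whether the series $h_{ij}$ can be chosen to be polynomials, and our method requires $q$ to be a prime power.

\section{Background, notations, and recollections}

We refer the reader to \cite{PP} for quadratic algebras, to \cite{Er} for the Golod--Shafarevich theorem, and to \cite{LV} for operads. All ideals are two-sided unless stated otherwise. Inequalities between power series are understood coefficientwise.

\subsection{Graded and complete algebras}

Let $V$ be a vector space of dimension $n$ over a field $\kk$. A \emph{graded algebra} is a quotient $A$ of the tensor algebra $T(V)$ by a proper homogeneous ideal, and its Poincar\'e series is $g_A(t)=\sum_j\dim(A_j)t^j$. If $A=T(V)/(R)$, where $R\subset V\otimes V$ has dimension $r$, the exact sequence
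\[
A\otimes R\to A\otimes V\to A\to\kk\to0
\]
gives the inequality
\begin{equation}\label{eq:GS}
(1-nt+rt^2)\,g_A(t)\ge1 .
\end{equation}
If equality holds, the leftmost map is injective. In that case, $A$ is Koszul of global dimension at most two.

We denote by $\widehat T$ the algebra of noncommutative power series on $V$, and by $\frm$ its maximal ideal. A \emph{complete algebra} is a quotient $S$ of $\widehat T$ by a proper closed ideal. We write $\frn^j$ for the image of $\frm^j$ in $S$, we write $\ord(s)$ for the largest $j$ with $s\in\frn^j$, and we put $\gr S=\bigoplus_j\frn^j/\frn^{j+1}$. If the closed ideal is generated by elements of $\frm^{d_1},\frm^{d_2},\ldots$, then Vinberg's form of the Golod--Shafarevich inequality \cite{Vi,Er} states that
\begin{equation}\label{eq:Vinberg}
\frac{\bigl(1-nt+\sum_it^{d_i}\bigr)\,g_{\gr S}(t)}{1-t}\ge\frac1{1-t}.
\end{equation}
In particular, $S$ is infinite-dimensional if $1-n\tau+\sum_i\tau^{d_i}\le0$ for some $\tau\in(0,1)$. Hence a complete algebra with $2q$ generators and fewer than $q^2$ relations in $\frm^2$ is never just infinite: take $\tau=1/q$, and add any nonzero relation of large order.

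\subsection{Pencils and sheaves on the projective line}\label{sec:pencils}

Here $\kk$ is algebraically closed. A \emph{pencil} $\sfK$ is a pair of linear maps $\kappa_0,\kappa_1\colon K'\to K$ between finite-dimensional spaces, called its source and its target. Let $t_0,t_1$ be homogeneous coordinates on $\PP$. Multiplication by $t_0$ and $t_1$ associates to a coherent sheaf $\calM$ the pencils
\[
\sfH^i(\calM)=\bigl(H^i(\calM(-1))\rightrightarrows H^i(\calM)\bigr),\qquad i=0,1 .
\]
We put $\sfY_\nu=\sfH^1(\calO(-\nu-1))$. For $\nu\ge0$, the target of this pencil has dimension $\nu$; for $\nu<0$, the pencil is zero. In the opposite direction, we denote by $\sh(\sfK)$ the cokernel of
\[
t_1\kappa_0-t_0\kappa_1\colon K'\otimes\calO(-1)\to K\otimes\calO .
\]
The functor $\sh$ preserves surjections.

We shall use Kronecker's classification of pencils \cite[Sec.~3.2]{Ri} in the following form. Every pencil $\sfK$ is isomorphic to a direct sum
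\begin{equation}\label{eq:Kronecker}
\sfH^0(\calM)\oplus\sfY_{\nu_1}\oplus\cdots\oplus\sfY_{\nu_s},
\end{equation}
where $\calM$ is a globally generated coherent sheaf; for any such decomposition, $\calM\cong\sh(\sfK)$. Moreover, there are no nonzero morphisms $\sfY_{\nu'}\to\sfY_\nu$ when $\nu'<\nu$.

\section{A Koszul algebra attached to a Frobenius correspondence}

In this section and the next one, $\kk$ has characteristic $p$. The statements about $B$ that we prove descend from the algebraic closure, so we assume $\kk$ algebraically closed.

We identify the space of generators of $B$ with $V=H^0(\PP,\calO(2q-1))$, the polynomials in $z$ of degree less than $2q$, by putting $e_i=z^i$. We also put $U=H^0(\PP,\calO(q-1))$. The sections
\[
x_0=1,\qquad x_1=z^q,\qquad y_0=1-z+z^q,\qquad y_1=1
\]
of $\calO(q)$ define two morphisms $x=x_1/x_0$ and $y=y_1/y_0$ from $\PP$ to $\PP$, both of degree $q$. The relations~\eqref{eq:rel} are a basis of the space
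\begin{equation}\label{eq:R}
R=\operatorname{span}\{\,y_1\xi\otimes x_0\eta-y_0\xi\otimes x_1\eta\ :\ \xi,\eta\in U\,\}\subset V\otimes V .
\end{equation}
The morphism $x$ is purely inseparable. The morphism $y$ is unramified at all $z\ne\infty$, since $1/y$ is a polynomial with derivative $-1$, and it has ramification index $q$ at $\infty$.

\begin{definition}
For a coherent sheaf $\calM$ on $\PP$, we put
\[
\Phi\calM=y_*\bigl(x^*\calM\otimes\calO(2q-1)\bigr).
\]
For a pencil $\sfK$, we define $\Phi\sfK$ as the pencil whose source is $K\otimes U$, whose target is the cokernel of
\[
K'\otimes U\to K\otimes V,\qquad c\otimes\eta\mapsto\kappa_1c\otimes x_0\eta-\kappa_0c\otimes x_1\eta ,
\]
and whose two maps are induced by $c\otimes\xi\mapsto c\otimes y_0\xi$ and $c\otimes\xi\mapsto c\otimes y_1\xi$.
\end{definition}

Both functors are additive and preserve surjections. The first one multiplies the length of a torsion sheaf by~$q$.

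\begin{proposition}\label{prop:Phi}\leavevmode
\begin{itemize}
\item[(i)] We have $\Phi\calO(\mu)\cong\calO(\mu+1)^{\oplus q}$ for all $\mu\in\mathbb Z$.
\item[(ii)] If $\calM$ is globally generated, then so is $\Phi\calM$, and $\Phi\sfH^0(\calM)\cong\sfH^0(\Phi\calM)$.
\item[(iii)] We have $\Phi\sfY_\nu\cong\sfY_{\nu-1}^{\oplus q}$.
\end{itemize}
\end{proposition}

\begin{proof}
The vector bundles $x_*\calO(-1)$ and $y_*\calO(-1)$ have rank $q$ and no cohomology, so both are isomorphic to $\calO(-1)^{\oplus q}$. Since $x^*\calO(\mu)\otimes\calO(2q-1)\cong\calO(-1)\otimes y^*\calO(\mu+2)$, the projection formula gives~(i). It follows that $\Phi$ preserves global generation.

In the same way, $x_*\calO(q-1)\cong U\otimes\calO$ and $x_*\calO(2q-1)\cong\calO(1)^{\oplus q}$. The Euler sequence for the latter bundle reads
\[
0\to U\otimes\calO(-1)\to V\otimes\calO\to x_*\calO(2q-1)\to0 ,
\]
where the first map sends $\eta$ to $x_0\eta\otimes t_1-x_1\eta\otimes t_0$. It remains exact after tensoring with any sheaf $\calM$. As $x$ and $y$ are finite, we have
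\[
H^i(\Phi\calM)=H^i\bigl(\calM\otimes x_*\calO(2q-1)\bigr),\qquad
H^i\bigl((\Phi\calM)(-1)\bigr)=H^i\bigl(\calM\otimes x_*\calO(q-1)\bigr)=H^i(\calM)\otimes U ,
\]
and multiplication by $t_0,t_1$ on $\Phi\calM$ corresponds to multiplication by $y_0,y_1$. The long exact cohomology sequence now shows that $\Phi\sfH^1(\calM)\cong\sfH^1(\Phi\calM)$ for all $\calM$, which together with (i) gives~(iii). It also shows that $\Phi\sfH^0(\calM)\cong\sfH^0(\Phi\calM)$ whenever $H^1(\calM(-1))=0$, which gives~(ii).
\end{proof}

To a graded quotient $A$ of $B$, we associate the pencils
\[
\sfK_j(A)=\bigl(A_{j-1}\otimes U\rightrightarrows A_j\bigr),\qquad\kappa_i(c\otimes\xi)=c\cdot(y_i\xi),\qquad j\ge0 .
\]
By \eqref{eq:R}, the multiplication $A_j\otimes V\to A_{j+1}$ induces a surjection of pencils
\begin{equation}\label{eq:step}
\Phi\sfK_j(A)\twoheadrightarrow\sfK_{j+1}(A).
\end{equation}
For $A=B$, it is an isomorphism, because $B_{j+1}$ is the cokernel of $B_{j-1}\otimes R\to B_j\otimes V$. Since $\sfK_0(B)=\sfH^0(\calO)$, Proposition~\ref{prop:Phi} implies that
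\begin{equation}\label{eq:KB}
\sfK_j(B)\cong\sfH^0(\Phi^j\calO),\qquad\Phi^j\calO\cong\calO(j)^{\oplus q^j}.
\end{equation}

The iterates of $\Phi$ have a geometric description. For $j\ge1$, let $C_j\subset(\PP)^j$ be the scheme defined by the equations
\[
y(z_i)=x(z_{i+1})\qquad(1\le i<j),
\]
and let $L_j$ be the restriction of $\calO(2q-1,\ldots,2q-1)$ to $C_j$. The morphisms $\alpha=x(z_1)$ and $\omega=y(z_j)$ from $C_j$ to $\PP$ are finite and flat of degree $q^j$. By base change,
\[
\Phi^j\calM=\omega_*(\alpha^*\calM\otimes L_j).
\]
In particular, $B_j=H^0(C_j,L_j)$, and the word $v_1\cdots v_j$ corresponds to the section $v_1(z_1)\cdots v_j(z_j)$.

\begin{proposition}\label{prop:Curves}
The curve $C_j$ is integral, and the morphism $(\alpha,\omega)\colon C_j\to\PP\times\PP$ is birational onto its image.
\end{proposition}

\begin{proof}
Put $F_0=\kk(\alpha)$. We show by induction that the generic fibre of $\alpha\colon C_j\to\PP$ is the spectrum of the field $F_j=F_0^{1/q^j}$, and that $z_j$ is not a $p$-th power in $F_j$. This is clear for $j=1$.

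Suppose that it holds for some $j$. Then $dz_j\ne0$. As $y$ is separable, $dy(z_j)\ne0$, so $y(z_j)$ is not a $p$-th power in $F_j$. The polynomial $X^q-y(z_j)$ is therefore irreducible over $F_j$. Adjoining its root $z_{j+1}$ gives a subfield of $F_j^{1/q}$ of degree $q$ over $F_j$, which must be $F_j^{1/q}$ itself. The isomorphism $F_j^{1/q}\to F_j$ given by the $q$-th power sends $z_{j+1}$ to $y(z_j)$, so $z_{j+1}$ is not a $p$-th power. This completes the induction.

Since $\alpha$ is flat, it follows that $C_j$ is integral. Its function field $F_j$ is purely inseparable over $\kk(\alpha)$, and it is separable over $\kk(\omega)$ because $d\omega\ne0$. Hence $F_j=\kk(\alpha,\omega)$.
\end{proof}

\begin{theorem}\label{th:Structure}
The algebra $B$ is a Koszul domain of global dimension two, and $g_B(t)=(1-qt)^{-2}$.
\end{theorem}

\begin{proof}
By \eqref{eq:KB}, we have $\dim B_j=(j+1)q^j$. Thus equality holds in \eqref{eq:GS}, and $B$ is Koszul of global dimension two. The product of an element of $B_i$ and an element of $B_j$ is the product of their pullbacks along the two surjections $C_{i+j}\to C_i$ and $C_{i+j}\to C_j$. These curves are integral, so the product of nonzero elements is nonzero.
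\end{proof}

\section{Proper quotients have linear growth}

\begin{theorem}\label{th:Ideals}
For every nonzero homogeneous ideal $J\subset B$, the dimensions of the components of $B/J$ are bounded.
\end{theorem}

\begin{proof}
We may assume that $J\ne B$. Choose a nonzero element $f\in J_d$, where $d\ge1$. We put $\sfK_j=\sfK_j(B/J)$ and $\calM_j=\sh(\sfK_j)$. By \eqref{eq:Kronecker} and Proposition~\ref{prop:Phi}, we have $\sh(\Phi\sfK_j)\cong\Phi\calM_j$. Hence \eqref{eq:step} gives surjections
\begin{equation}\label{eq:sheafstep}
\Phi\calM_j\twoheadrightarrow\calM_{j+1}.
\end{equation}
We first show that these sheaves are eventually torsion, then bound their lengths, and finally bound the remaining summands of $\sfK_j$.

\smallskip

\emph{Step 1. There is an integer $\ell$ such that, for all $j\ge j_0:=q^d+d$, every stalk of $\calM_j$ is annihilated by the $\ell$-th power of the maximal ideal.}

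Let $\pi=(\alpha,\omega)\colon C_d\to\PP\times\PP$, and let $\Gamma$ be its image. By Proposition~\ref{prop:Curves}, $\Gamma$ is an integral curve of bidegree $(q^d,q^d)$, and $\pi_*L_d$ is a torsion-free sheaf of rank one on $\Gamma$. The section $f$ therefore gives an exact sequence
\[
0\to\calO_\Gamma\xrightarrow{\ f\ }\pi_*L_d\to\mathcal Q\to0
\]
in which $\mathcal Q$ has finite length; we call this length $\ell$. Let $i\ge q^d$. Twisting by $\calO(i,0)$ and applying the second projection, which is finite on $\Gamma$, we obtain an exact sequence
\[
0\to\pr_{2*}\calO_\Gamma(i,0)\to\Phi^d\calO(i)\to\mathcal N_i\to0 ,
\]
where $\mathcal N_i$ has length $\ell$. The ideal sheaf of $\Gamma$ is $\calO(-q^d,-q^d)$, and $R^1\pr_{2*}\calO(i-q^d,-q^d)=0$. So the map $H^0(\calO(i))\otimes\calO\to\pr_{2*}\calO_\Gamma(i,0)$ is surjective. In other words, $\mathcal N_i$ is the quotient of $\Phi^d\calO(i)$ by the subsheaf generated by the sections $\alpha^*c\cdot f$ with $c\in H^0(\calO(i))$.

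The map $H^0(\calM)\to H^0(\Phi^d\calM)$ given by $c\mapsto\alpha^*c\cdot f$ is natural in $\calM$, and for $\calM=\Phi^i\calO$ it is the right multiplication by $f$ in $B$. Since $\Phi^i\calO\cong\calO(i)^{\oplus q^i}$, the quotient of $\Phi^{i+d}\calO$ by the subsheaf generated by $B_if$ is $\mathcal N_i^{\oplus q^i}$. On the other hand, the surjection $\sfK_{i+d}(B)\to\sfK_{i+d}$ induces a surjection $\Phi^{i+d}\calO\to\calM_{i+d}$ that kills all sections from $J_{i+d}\supset B_if$. Thus $\calM_{i+d}$ is a quotient of $\mathcal N_i^{\oplus q^i}$, which proves the claim.

\smallskip

\emph{Step 2. The lengths of the sheaves $\calM_j$ with $j\ge j_0$ are bounded.}

The morphism $x$ is bijective on points, so the map $\sigma=y\circ x^{-1}$ is well defined on $\PP(\kk)$. We have
\[
\sigma(\infty)=0,\qquad\sigma(0)=1,\qquad\sigma(1)=1 .
\]
Let $\varepsilon(s)$ be the ramification index of $y$ at $x^{-1}(s)$, so that $\varepsilon(\infty)=q$ and $\varepsilon(s)=1$ for $s\ne\infty$. Put $w(s)=q$ if $\sigma^i(s)=\infty$ for some $i\ge0$, and $w(s)=1$ otherwise. The forward orbit of $0$ does not contain $\infty$, and therefore
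\[
\varepsilon(s)\,w(\sigma(s))=w(s)\qquad\text{for all }s .
\]

Let $\gamma_j(s)$ be the dimension of the fibre of $\calM_j$ at $s$. The fibre of $\Phi\calM_j$ at a point $s'$ is the space of sections of $x^*\calM_j\otimes\calO(2q-1)$ over the scheme $y^{-1}(s')$. At the point $x^{-1}(s)$ with $\sigma(s)=s'$, this scheme has length $\varepsilon(s)$, and the sheaf has $\gamma_j(s)$ generators. So \eqref{eq:sheafstep} implies that
\[
\gamma_{j+1}(s')\le\sum_{\sigma(s)=s'}\varepsilon(s)\,\gamma_j(s).
\]
Multiplying by $w(s')$ and summing, we see that $\sum_sw(s)\gamma_j(s)$ is non-increasing in $j$. By Step~1, this sum is finite for $j\ge j_0$, and the length of $\calM_j$ is at most $\ell\sum_s\gamma_j(s)$. The claim follows. We denote by $\lambda$ a bound for these lengths.

\smallskip

\emph{Step 3. The dimensions of the targets of the pencils $\sfK_j$ are bounded.}

For $j\ge j_0$, write $\sfK_j\cong\sfH^0(\calM_j)\oplus\mathsf Z_j$, where $\mathsf Z_j$ is a direct sum of pencils $\sfY_\nu$. Let $N_j$ be the largest index $\nu$ that occurs, with $N_j=0$ if $\mathsf Z_j=0$. By \eqref{eq:step} and Proposition~\ref{prop:Phi}, the pencil $\sfK_{j+1}$ is a quotient of $\sfH^0(\Phi\calM_j)\oplus\Phi\mathsf Z_j$, and $\Phi\mathsf Z_j$ is a sum of pencils $\sfY_{\nu'}$ with $\nu'<N_j$.

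Suppose that $\sfY_\nu$ is a summand of $\sfK_{j+1}$ with $\nu\ge N_j$. There are no nonzero morphisms from $\Phi\mathsf Z_j$ to $\sfY_\nu$, so $\sfY_\nu$ is a quotient of $\sfH^0(\Phi\calM_j)$. Comparing the targets gives $\nu\le q\lambda$. Hence $N_{j+1}\le\max(N_j,q\lambda)$, and all $N_j$ are bounded by $N=\max(N_{j_0},q\lambda)$.

By Proposition~\ref{prop:Phi}(iii), the target of $\Phi^N\mathsf Z_j$ is zero. As $\sfK_{j+N}$ is a quotient of $\Phi^N\sfK_j$, we conclude that
\[
\dim(B/J)_{j+N}\le\dim H^0(\Phi^N\calM_j)\le q^N\lambda\qquad\text{for all }j\ge j_0 . \qedhere
\]
\end{proof}

If $J$ is a nonzero ideal that is not homogeneous, the top degree components of its elements span a nonzero homogeneous ideal. So every proper quotient of $B$ has Gelfand--Kirillov dimension at most one. By the theorem of Small, Stafford and Warfield \cite{SSW}, every such quotient satisfies a polynomial identity.

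\section{Just infinite complete algebras}

In this section, $\kk$ is a finite field of characteristic $p$, and we write $n=2q$, $r=q^2$. For $h=(h_{ij})\in(\frm^3)^r$, we denote by $A_h$ the quotient of $\widehat T$ by the closed ideal generated by the elements $g_{ij}+h_{ij}$. The compact group $(\frm^3)^r$ carries its Haar probability measure.

\begin{proposition}\label{prop:gr}
For every $h$, we have $\gr A_h\cong B$. In particular, $A_h$ is a domain of exponential growth.
\end{proposition}

\begin{proof}
The algebra $\gr A_h$ is a quotient of $B$. Multiplying \eqref{eq:Vinberg} by the series $(1-qt)^{-2}=g_B(t)$, whose coefficients are positive, we obtain $g_{\gr A_h}(t)/(1-t)\ge g_B(t)/(1-t)$. So the quotient map is injective.
\end{proof}

By Theorem~\ref{th:Ideals}, it remains to get rid of quotients of linear growth. The next result reduces this to a countable problem.

\begin{proposition}\label{prop:Countable}
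There is a countable family $\mathcal C$ of infinite complete $\kk$-algebras with the following property. If $S$ is an infinite complete algebra and the components of $\gr S$ have bounded dimensions, then $S$ maps continuously onto a member of $\mathcal C$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ consist of the complete algebras that are isomorphic to a compact open subring of a finite-dimensional simple algebra over a local field containing $\kk$, one from each isomorphism class. Such a simple algebra is determined by its centre, its dimension and its Hasse invariant, and the centre is a field of Laurent series over a finite extension of $\kk$ \cite{We}. So there are countably many such simple algebras, and each has countably many compact open subsets. Hence $\mathcal C$ is countable.

Let $S$ be as in the statement, with $\dim(\gr S)_j\le C$ for all $j$. We first find an element that is not nilpotent in $\gr S$. Call a word in the generators \emph{normal} if, in $\gr S$, it is not a linear combination of lexicographically smaller words of the same length. Normal words form a basis of $\gr S$, and subwords of normal words are normal. By K\"onig's lemma, there is an infinite word all of whose finite subwords are normal. It has at most $C$ subwords of each length, so it is eventually periodic, by the theorem of Morse and Hedlund \cite{MH}. Its period gives an element $u\in S$ and an integer $d\ge1$ such that $\ord(u^i)=di$ for all $i$.

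Next, we construct a matrix representation of $S$. For $s\in S$, the sequence $\ord(u^is)-di$ is non-decreasing; let $v(s)\in\{0,1,\ldots,\infty\}$ be its limit. Then
\[
v(1)=0,\qquad v(s+s')\ge\min(v(s),v(s')),\qquad v(us)=v(s)+d,\qquad v(ss')\ge v(s)+\ord(s').
\]
The sets $F_a=\{s:v(s)\ge a\}$ form a decreasing filtration of $S=F_0$ by right ideals. Left multiplication by $u$ makes $G=\bigoplus_aF_a/F_{a+1}$ a nonzero torsion-free graded $\kk[u]$-module.

We claim that $\dim F_a/F_{a+1}\le C$. Indeed, let $W\subset F_a$ be a finite-dimensional subspace with $W\cap F_{a+1}=0$. As $W$ is a finite set, there is an $i$ such that $\ord(u^is)=a+di$ for all nonzero $s\in W$. So $W$ embeds in $(\gr S)_{a+di}$, which proves the claim.

It follows that $G$ is a free $\kk[u]$-module of finite rank. Lifting a homogeneous basis, we see that $M=\varprojlim S/F_a$ is a free $\kk[[u]]$-module of finite rank, and that its topology is the $u$-adic one. Right multiplication gives a $\kk[[u]]$-linear action of $S$ on $M$. This action is continuous because $F_a\frn^b\subset F_{a+b}$. The ideal $\frn$ does not act nilpotently, because $v(u^i)$ is finite for all $i$.

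Finally, let $K=\kk((u))$. The ideal $\frn$ acts nontrivially on some composition factor of the representation $K\otimes_{\kk[[u]]}M$. Let $S'$ be the image of $S$ in the algebra of endomorphisms of this factor. It is a compact quotient of $S$, its maximal ideal $\frn'$ is nonzero, and its $K$-span $\Sigma$ is a finite-dimensional simple $K$-algebra. Since $S'$ spans $\Sigma$ over a central subfield, it is a prime ring, and it satisfies a polynomial identity. By a theorem of Rowen \cite{Ro}, every nonzero ideal of a prime ring with a polynomial identity contains a nonzero central element. Choose such an element $c\in\frn'$.

The element $c$ lies in the centre of $\Sigma$, which is a local field, and $c^i\to0$. Therefore that centre, and hence $\Sigma$, is finite-dimensional over $\kk((c))$. The $\kk((c))$-span $D$ of $S'$ is a finite-dimensional prime algebra, so it is simple. The ring $S'$ is a compact $\kk[[c]]$-submodule of $D$ that spans $D$, so it is open in $D$. Thus $S'$ is isomorphic to a member of $\mathcal C$.
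\end{proof}

\begin{theorem}\label{th:JustInfinite}
Suppose that $q\ge3$. Then $A_h$ is just infinite for all $h$ outside a set of measure zero.
\end{theorem}

\begin{proof}
Suppose that $A_h$ has a nonzero closed ideal $J$ of infinite codimension. The lowest order terms of the elements of $J$ span a nonzero ideal of $\gr A_h=B$. By Theorem~\ref{th:Ideals}, the components of $\gr(A_h/J)$ have bounded dimensions. By Proposition~\ref{prop:Countable}, the algebra $A_h$ maps onto a member of $\mathcal C$. As $\mathcal C$ is countable, it suffices to show that, for a fixed infinite complete algebra $S$, the set of those $h$ for which $A_h$ maps continuously onto $S$ has measure zero.

Let $S_j=S/\frn^j$, and let $\frr$ be the maximal ideal of this finite algebra. A continuous surjection $A_h\to S_j$ is the same as a tuple $X\in\frr^n$ that generates $S_j$ and satisfies the $r$ equations
\[
h_{ab}(X)=-g_{ab}(X)\qquad(0\le a,b<q).
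\]
Fix a generating tuple $X$. Evaluation at $X$ is a continuous surjective homomorphism of groups $\frm^3\to\frr^3$, so the equations hold with probability at most $|\frr^3|^{-r}$. Moreover, the existence of $X$ implies that $\dim\frr/\frr^3\le n+n^2$. There are at most $|\frr|^n$ tuples, so the probability that $A_h$ maps onto $S_j$ is at most
\[
|\kk|^{r(n+n^2)}\,|\frr|^{\,n-r}.
\]
Since $q\ge3$, we have $r>n$, and since $S$ is infinite, $|\frr|\to\infty$ as $j\to\infty$. The bound therefore tends to zero, as required.
\end{proof}

In particular, if $q\ge3$ and one draws $q^2$ relations at random from $\frm^2$, then the resulting complete algebra on $2q$ generators is just infinite with positive probability. Indeed, the quadratic parts of the relations coincide with \eqref{eq:rel} with positive probability, and they are independent of the terms of higher order.

\section{Generic algebras and enveloping operads}

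\subsection{Lifting to characteristic zero and to generic relations}

Although the proof of Theorem~\ref{th:Ideals} relies on the Frobenius morphism, its conclusion holds for every lift of $B$.

\begin{corollary}\label{cor:Generic}
Let $K$ be a field of characteristic $0$ or $p$. Let $A$ be a $K$-algebra with $2q$ generators and $q^2$ quadratic relations. Suppose either that the relations are \eqref{eq:rel}, or that their coefficients are algebraically independent over the prime field. Then $A$ is a Koszul domain of global dimension two with $g_A(t)=(1-qt)^{-2}$, and for every nonzero homogeneous ideal $J$, the dimensions of the components of $A/J$ are bounded.
\end{corollary}

\begin{proof}
In both cases, the subring of $K$ generated by the coefficients has a homomorphism to $\mathbb F_p$ that takes the relations to \eqref{eq:rel}. By Chevalley's extension theorem, there is a valuation ring $O$ of $K$, with residue field $\kk$ of characteristic $p$, such that the relations have coefficients in $O$ and reduce to \eqref{eq:rel}. Let $A_O$ be the $O$-algebra that they define. Its generic fibre is $A$, and its special fibre is $B$.

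By Nakayama's lemma, $g_A(t)\le g_B(t)$, and by \eqref{eq:GS}, $g_A(t)\ge(1-qt)^{-2}=g_B(t)$. So equality holds in \eqref{eq:GS}, and the components of $A_O$ are free $O$-modules. Any nonzero homogeneous element of $A$ can be rescaled so that its reduction is defined and nonzero. Since $B$ is a domain, so is $A$.

Each $J_j\cap A_O$ is a direct summand of $(A_O)_j$, since a finitely generated torsion-free module over a valuation ring is free. The reduction of $J\cap A_O$ is therefore a nonzero homogeneous ideal $\overline J$ of $B$ with $g_{B/\overline J}(t)=g_{A/J}(t)$. It remains to apply Theorem~\ref{th:Ideals}.
\end{proof}

\subsection{Koszul operads}

The min-envelope $\mathcal U_{\min}(A)$ of a graded algebra $A$ is the nonsymmetric operad with $\mathcal U_{\min}(A)(j)=A_{j-1}$ in which $\circ_1$ is the product of $A$, and the compositions $\circ_i$ with $i\ge2$ vanish on operations of arity at least two. For a quadratic algebra $A$, this operad is quadratic, and it is Koszul if and only if $A$ is \cite[Th.~2.3 and Cor.~3.2]{Do}.

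\begin{corollary}\label{cor:Operad}
Over any field of characteristic $0$ or $p$, there is a Koszul nonsymmetric operad $\mathcal P$, generated by $2q$ binary operations, such that $\dim\mathcal P(j)=jq^{j-1}$ and every proper quotient of $\mathcal P$ has components of bounded dimension.
\end{corollary}

\begin{proof}
Take $\mathcal P=\mathcal U_{\min}(B)$. By the description above, its operadic ideals are precisely the homogeneous ideals of $B$, so Corollary~\ref{cor:Generic} applies.
\end{proof}

The min-envelope of the tensor product of two free algebras on $q$ generators is also Koszul and has the same Poincar\'e series as $\mathcal P$, but it has proper quotients of exponential growth. Thus, at the Golod--Shafarevich threshold, the Poincar\'e series of a Koszul algebra or operad and of its Koszul dual do not determine whether it has large proper quotients.

\end{document}
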